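# Dually weighted planar maps and the exponent of pure gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random triangulations in which a vertex of degree $k$ has weight $k^\alpha$ or $e^{-\beta(k-6)^2/k}$ have long been used to test the universality of two-dimensional quantum gravity. Simulations, and one model solved by Kazakov, Staudacher and Wynter, suggest that such curvature weights do not change the critical exponent. We prove this for all $\alpha\ge-1$ and all real $\beta$. More generally, we consider triangulations, quadrangulations and general planar maps whose degree weights satisfy a ratio condition and a divergence condition. We show that the total weight of the rooted maps with $n$ edges is asymptotic to $C\gamma^n n^{-5/2}$, and that $\gamma$ depends analytically on the weights.

## 1. Introduction

Tutte [T] showed that the number of rooted planar maps with $n$ edges is asymptotic to $C\gamma^nn^{-5/2}$. The constants depend on the class of maps, but the exponent is expected to be universal. In two-dimensional quantum gravity, this is the statement that the string susceptibility equals $-1/2$. It has been proved for maps with restricted face degrees or, dually, restricted vertex degrees [BC, CDK]. These methods control only one of the two degree statistics. Apart from modifications in a few small degrees, as in [Be], the other one must be left free.

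In physics one needs to control both, because the vertex degrees of a triangulation are its curvature. The measure term $\prod_v\deg(v)^\alpha$ was studied in [BKKM, DJKP], and the curvature-squared action $\beta\sum_v(\deg v-6)^2/\deg v$ in [ITY]. The basic question is whether a strong coupling of this kind produces a new, flatter phase. Numerical evidence says that it does not (see also [BCT]). Using a character expansion of Di Francesco and Itzykson [DI1], Kazakov, Staudacher and Wynter [KSW1, KSW2] solved one such model by a saddle point calculation. It consists of quadrangulations with even vertex degrees and geometric weights from degree four on. They found no flattening transition and left the universality of this conclusion open. We are not aware of a proof for either of the two classical families. The goal of this paper is to give one.

Our argument does not solve the models. It has three ingredients. The first is a bilinear identity for the generating function of genus zero coverings with three branch points. Like the recursions in [V], it comes from a divisor on a one-parameter family of coverings. For bounded degrees, Rossi [R] expressed the Gromov–Witten potential of an orbifold projective line through this generating function, so a Frobenius structure is to be expected. The idea of extracting a critical exponent from such a structure goes back to [DI2].

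The second ingredient is a version of Givental's observation [G] that the graph of the differential of a genus zero potential is ruled. The flow along a ruling stays regular at the critical point, and we use it to transport analyticity from the subcritical region. The third ingredient is positivity, which forces the singularity to be a simple fold.

### 1.1. Dually weighted maps

A planar map is a connected graph embedded in the oriented sphere, with loops and multiple edges allowed. It is rooted if one corner is marked. For non-negative sequences $q=(q_k)_{k\ge1}$ and $p=(p_k)_{k\geq 1}$, put
$$Z_n=\sum_M\ \prod_{\text{vertices }v}q_{\deg v}\prod_{\text{faces }f}p_{\deg f},$$
where $M$ runs over the rooted planar maps with $n$ edges.

**Definition 1.1.** A sequence $q$ is *regular* if all $q_k>0$, the ratio $q_k/q_{k+1}$ has a limit $R\in(0,\infty)$, and $\sum_k q_kR^k=\infty$.

We consider two cases.

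- **(T)** $q$ is regular and $p_k=\delta_{k,3}$. We put $\varpi=3$.
- **(M)** $q$ and $p$ are both regular. We put $\varpi=1$.

Case (T) is that of triangulations. By Tutte's bijection, case (M) with $p=q$ is that of quadrangulations with $n$ faces and vertex weights $q$. Replacing $q_k$ by $q_kR^k$ multiplies $Z_n$ by $R^{2n}$, and similarly for $p$. In the proofs we therefore assume $R=1$.

### 1.2. Dessins and their potential

A *dessin* $D$ is a planar map whose faces are black and white, each edge separating the two colours. Its *cells* of colours $1,2,3$ are its black faces, white faces and vertices. A face with $k$ sides, or a vertex with $2k$ half-edges, has degree $k$.

Dessins with $n=n(D)$ edges correspond to connected genus zero coverings of $\mathbb P^1$ of degree $n$ unramified outside three fixed points. The degrees of the cells of each colour add up to $n$, and there are $n+2$ cells in total.

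The *type* of a cell of colour $i$ and degree $k$ is $a=(i,k)$, and we write $|a|=k$. Given weights $x=(x_a)$, put
$$\operatorname{wt}(D)=\frac1{|\operatorname{Aut}D|}\prod_{\text{cells}}x_{\text{type}},\qquad F=\sum_D\operatorname{wt}(D),\qquad H_m=\sum_Dn(D)^m\operatorname{wt}(D).$$
We write $\partial_a=\partial/\partial x_a$, $F_a=\partial_aF$, $F_{ab}=\partial_a\partial_bF$, and so on. Put also $G_a=\partial_aH_1$ and $H=H_3$.

Let $o=(1,2)$. Define $x(\tau)$ by $x_o=\tau$, $x_{1,k}=0$ for $k\ne2$, $x_{2,k}=p_k$ and $x_{3,k}=q_k$. Thickening the edges of a map into black digons gives
$$F(x(\tau))=\sum_n\frac{Z_n}{2n}\tau^n.\tag{1}$$
The radius of convergence $\tau_c$ lies in $(0,\infty)$, because the number of maps is at most exponential and the weight of each is between two exponentials. Put $x^c=x(\tau_c)$.

### 1.3. Main result

**Theorem 1.2.** *Assume* (T) *or* (M).

a) *There is a constant $C>0$ such that, as $n\to\infty$ along the multiples of $\varpi$,*
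$$Z_n\sim C\,\tau_c^{-n}\,n^{-5/2}.$$

b) *Let $\omega_k,\omega_k'\in\mathbb R^m$ be $O(k)$, and replace $q_k,p_k$ by $q_ke^{y\cdot\omega_k},\,p_ke^{y\cdot\omega'_k}$. Then the radius of convergence $\tau_c(y)$ is real-analytic near $y=0$.*

**Corollary 1.3.** *Planar triangulations with vertex weights $k^\alpha e^{-\beta(k-6)^2/k}$ have the counting exponent $5/2$ for all $\alpha\ge-1$ and $\beta\in\mathbb R$. Their free energy $-\log\tau_c$ is real-analytic in $(\alpha,\beta)$ throughout this region.*

Some hypothesis on the weights is needed: finely tuned summable power weights give other exponents even when only the faces are weighted [LGM]. We do not treat $\alpha<-1$, weights that decay faster than exponentially, or triangulations without loops and multiple edges.

### 1.4. Structure of the paper

Section 2 proves the bilinear identity and bounds the second derivatives of $F$ up to the critical point. Section 3 shows that the third derivatives are governed by a finite-dimensional space, and constructs the regular flows. In Section 4 we prove that the third derivatives must blow up at criticality. The singularity is identified in Section 5, and Theorem 1.2 is proved in Section 6.

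## 2. The bilinear identity

### 2.1. Coverings with a moving branch point

**Proposition 2.1.** *For $a=(j,m)$ and $b=(j',m')$ we have*
$$\begin{aligned}
&\delta_{jj'}(m+m')F_{(j,m+m')}+\sum_l(m+l)x_{j,l}F_{(j,m+l),b}+\sum_{k+l=m}kl\,F_{(j,k),b}F_{(j,l)}\\
&\quad=m\Big(\sum_lx_{j',l}F_{a,(j',m'+l)}+\sum_{k+l=m'}l\,F_{a,(j',k)}F_{(j',l)}+\sum_{i,k,l}l\,x_{i,k+l}F_{a,(i,k)}F_{b,(i,l)}\Big),
\end{aligned}\tag{2}$$
*where $k,l\ge1$.*

*Proof.* Fix the branch points $z_1,z_2,z_3$, the ramification over them, and a local coordinate $\xi$ at $z_j$. For $t\notin\{z_i\}$, consider the finitely many connected genus zero coverings $f$ with the following data:

- two distinct marked points $\mathsf a,\mathsf b$, of types $a,b$, over the $z_i$;
- one simple critical point $\mathsf c$ over $t$, and no further ramification.

Let $\zeta$ be the coordinate on the source with $\mathsf a=0$, $\mathsf b=\infty$, $\mathsf c=1$, and write $\xi\circ f=A\zeta^m+\cdots$. The product of the numbers $A$ over all these coverings is a nowhere vanishing holomorphic function of $t$. We will see that each branch satisfies $|A|\asymp\epsilon^\nu$ as $\epsilon=|t-z_i|\to0$. The sum of all the exponents $\nu$ at the three points is therefore zero.

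As $t\to z_i$, the covering tends to an admissible covering [HM] of a sphere with a bubble containing $z_i$ and $t$. Let $\Gamma$ be the component containing $\mathsf c$. The other components over the bubble are cyclic coverings and may be contracted. There are two possibilities.

(I) $\Gamma$ has two points over $z_i$, of degrees $k$ and $l$, and is attached to a cell of degree $k+l$ of one dessin. With the first point distinguished, there are $k+l$ such branches.

(II) $\Gamma$ has one point over $z_i$, of degree $k+l$, and joins cells of degrees $k$ and $l$ of two dessins. There are $kl$ such branches.

These multiplicities count the transpositions that cut or join the corresponding cycles. A node of degree $d$ has smoothing parameter $\asymp\epsilon^{1/d}$.

If $\mathsf a\in\Gamma$, then $\zeta$ tends to a coordinate on $\Gamma$, so $\nu=1$. The left side of (2) counts these branches: type (I) with $\mathsf b\in\Gamma$, type (I) with $\mathsf b\notin\Gamma$, and type (II).

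Otherwise $\mathsf a$ lies on a dessin attached to $\Gamma$ by a node of some degree $d$. If $\mathsf b$ lies on the same dessin, then $\nu=0$. If not, then, seen from this dessin, $\mathsf b$ and $\mathsf c$ are at distance $\asymp\epsilon^{1/d}$, so $\nu=-m/d$. Such branches are of type (I) with $\mathsf b\in\Gamma$, of type (II) with $\mathsf b\in\Gamma$, or of type (II) with $\mathsf b$ on the other dessin. They give the right side of (2). ∎

### 2.2. Two surgeries

Call $a$ *active* if $x^c_a>0$. Colour $3$, and colour $2$ in case (M), are called *regular*. The other colours are called *finite*. A finite colour $i$ has a single active degree $d_i$, with $d_1=2$ and $d_2=3$.

For $K\geq 3$, the *slice* $E_K\cong\mathbb C^{3K}$ consists of the weights with $x_a=x_a^c$ for $|a|>K$. A weight $x\ge0$ is *admissible* if it lies in some slice and $\frac12<x_a/x_a^c<2$ for all active $a$. It is *subcritical* if in addition $\sum_D\operatorname{wt}(D)e^{\epsilon n(D)}<\infty$ for some $\epsilon>0$. Thus $x(\tau)$ is subcritical for $\tau_c/2<\tau<\tau_c$, and $x^c$ is not.

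For a regular colour $i$ and any $\epsilon>0$ we have, uniformly in admissible $x$,
$$C_\epsilon^{-1}e^{-\epsilon k}\le x_{i,k+l}/x_{i,l}\le C_\epsilon e^{\epsilon k}.\tag{3}$$

*Insertion.* For each $a$, fix a dessin $D_a$ with a marked cell of type $a$ and all other cells active. A pyramid with a black or white base will do for $a$ a face, and a bipyramid for $a$ a vertex. Fix also a non-loop edge of $D_a$, not incident to the marked cell if that cell is a vertex. Given an edge of a dessin $D$, slit both edges open and sew the two dessins together, matching the colours. The faces of $D$ are unchanged, and at most two vertex degrees increase, by bounded amounts. By (3), the weight changes by a bounded factor.

*Repair.* A white face of degree $k$ can be filled with $k$ white triangles around a new vertex, separated by black digons. A black face can be lined with black digons, after which the remaining white face is filled in the same way. All new cells are active, and the weight, not counting that of the old face, is multiplied by at least $C^{-k}$.

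Both operations can be undone once a suitable edge of the new piece is marked.

**Lemma 2.2.** a) *For admissible $x$ we have $cH_m\le F_{a_1\dots a_m}\le CH_m$, where $c,C>0$ depend only on the indices.*

b) *A subcritical weight remains subcritical if finitely many coordinates are increased slightly.*

*Proof.* a) The sum $H_m$ counts dessins with $m$ marked edges. Inserting $D_{a_1},\dots,D_{a_m}$ at these edges gives the lower bound. For the upper bound, repair the marked cells of finite colour and mark an edge in each. A marked cell of regular colour has weight bounded below and can be chosen in at most $n$ ways.

b) Multiplying an active coordinate by $1+\epsilon$ multiplies $\operatorname{wt}(D)$ by at most $(1+\epsilon)^{n}$. Adding $\epsilon$ to an inactive coordinate amounts to marking a set of cells, each with weight $\epsilon$. After repairing them, a dessin with $n$ edges is obtained with total extra factor at most $(1+C\epsilon)^n$. ∎

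### 2.3. Bounds up to the critical point

For a triple $\rho=(\rho_i)$ and $a=(i,k)$, write $\rho^a=\rho_i^k$.

**Proposition 2.3.** *There are $C$ and $\rho$, with $\rho_i<1$ for the regular colours, such that all subcritical $x$ satisfy*
$$H_2\le C,\qquad F_a\le C\rho^a,\qquad F_{ab}\le C\rho^a\rho^b.$$

*Proof.* Put $\ell=(3,1)$. By (3), and since the vertex degrees add up to $n$,
$$\sum_l(1+l)x_{3,l}F_{(3,1+l),b}\le CG_b .$$
Taking $a=b=\ell$ in (2) gives $x_{3,2}F_{\ell\ell}^2\le2F_{(3,2)}+CG_\ell\le CH_2$. Since $F_{\ell\ell}\ge cH_2$, this bounds $H_2$.

Let $i$ be a regular colour. Taking $a=\ell$ and $b=(i,k)$ in (2) gives
$$\sum_lx_{i,l}F_{\ell,(i,k+l)}\le G_{(i,k+1)}+CG_{(i,k)}.\tag{4}$$
The tails $U_m=\sum_{k\ge m}G_{(i,k)}$ are finite, by (3) and subcriticality. Inserting $D_\ell$ at the marked edge does not decrease any degree, so $\sum_{k\ge m}F_{\ell,(i,k)}\ge cU_m$. Summing (4) over $k\ge m$, we get
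$$U_{m+J}\sum_{l\le J}x_{i,l}\le CU_m\qquad\text{for every }J.$$
Because $\sum_lx_{i,l}^c=\infty$, there is a $J$ with $U_{m+J}\le U_m/2$ for all $m$. Then $U_1\le2\sum_{k\le J}G_{(i,k)}\le CH_2$. Hence $U_m$ decays exponentially, uniformly in $x$.

If $a$ and $b$ have regular colours, then $F_a\le G_a$ and $F_{ab}^2\le G_aG_b/(x_ax_b)$. If $a$ has finite colour, repair gives $F_a\le C^{|a|}H_1$. It also gives $F_{ab}\le C^{|a|}U_{|b|}$ when $b$ has regular colour, and $F_{ab}\le C^{|a|+|b|}H_2$ otherwise. Together with (3), these bounds prove the claim. ∎

## 3. The Frobenius structure

### 3.1. States and tangent spaces

For subcritical $x$, put $W(x)=(x,(F_a),(F_{ab}))$. By Lemma 2.2 b), in every slice $W$ is holomorphic near the subcritical weights, and the bounds of Proposition 2.3 persist there.

A *state* is a coordinatewise limit of a sequence $W(x_j)$, with the $x_j$ subcritical and in a fixed slice. We keep the notation $F_a,F_{ab},G_a$ for the limits. They satisfy (2) by dominated convergence, and $G_a\ge F_a>0$ by Lemma 2.2.

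We work with triples of Laurent series in $w$, multiplied componentwise. Let $e_i$ be the three idempotents, so that $1=e_1+e_2+e_3$. Put $w^{\pm a}=w^{\pm k}e_i$ for $a=(i,k)$, and $\partial=w\,d/dw$. Let $\langle g\rangle$ be the sum of the three constant terms of $g$. To a state we attach
$$L=\sum_ax_aw^a+\sum_a|a|F_aw^{-a},\qquad S_a=\frac{w^a}{|a|}-\sum_bF_{ab}w^{-b},\qquad v_a=\partial S_a .$$
At a subcritical weight, $v_a=\partial_aL$. A series like $L$ also appears in [KSW2].

Fix a state $W^*$. Choose $r_i>\rho_i$ and $\varepsilon>0$ such that the annuli $r_i\le|w|\le e^{5\varepsilon}r_i$ lie inside the domain of convergence of $L$ and contain no zero of $\partial L$. For $0\le\sigma\le5\varepsilon$, let $\mathcal A_\sigma$ be the Banach algebra of triples that converge absolutely on the circles $|w|=e^\sigma r_i$. Then $\partial L$ is invertible in $\mathcal A_\sigma$. Unless stated otherwise, $\sigma=4\varepsilon$.

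Let $T\subset\mathcal A_\sigma$ be the closed span of $1$ and the $v_a$. Let $\mathcal S$ be the closed span of the $e_i-e_j$ and the $S_a$. An element of either space is determined by its *free part*, that is, its coefficients at non-negative powers of $w$. We write $v=v^0\cdot1+\sum v^av_a$ for $v\in T$. The symmetry of $F_{ab}$ says that $T$ and $\mathcal S$ are each other's orthogonal complements for the pairing $\langle gg'\rangle$.

Define
$$\lambda g=Lg-\langle e_1g\rangle e_1\partial L,\qquad\mu g=Lg-\langle e_1g\,\partial L\rangle e_1.$$
These operators are adjoint to each other, and
$$\lambda(g\,\partial L)=(\mu g)\,\partial L,\qquad\partial\mu g=\lambda\partial g+g\,\partial L.\tag{5}$$

**Proposition 3.1.** *We have $\lambda T\subset T$, $\mu\mathcal S\subset\mathcal S$ and $\mathcal S\,\partial L\subset T$. The quotient $N=T/\mathcal S\,\partial L$ is finite-dimensional and independent of $\sigma$, and $\lambda$ acts on it.*

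*Proof.* Identity (2) says exactly that $\langle LS_av_b\rangle=0$. Counting degrees gives $\langle e_iLv_b\rangle=G_b$ for each $i$, and $\langle e_1S_a\partial L\rangle=-G_a$. Euler's formula gives $\langle LS_a\rangle=F_a-\sum_bx_bF_{ab}=-G_a$. Hence $\langle S\,\lambda v\rangle=0$ for all generators $S$ of $\mathcal S$ and $v$ of $T$. This proves the first two inclusions. The third, and the action on $N$, follow from (5).

In terms of free parts, the injective map $S\mapsto S\,\partial L$ differs by a compact operator from a Toeplitz operator with nowhere vanishing symbol $\partial L$. Such an operator is Fredholm on $\ell^1$, with index given by the winding numbers [BS]. So $\dim N$ is finite and independent of $\sigma$. As $\sigma$ increases, the spaces of free parts decrease and remain dense. The dual spaces $N^*$ thus inject into one another, and therefore coincide. ∎

We regard $\varphi\in N^*$ as a functional on $T$ and put $\varphi_a=\varphi(v_a)$. Taking $\sigma=0$ shows that $\varphi_a=O(r^a)$.

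For $0\le\sigma\le\varepsilon$, let $\mathcal B_\sigma$ be the space of triples $W=(x,f,B)$ with $x\in E_K\cong\mathbb C^{3K}$, normed by
$$|x|+\sum_a|a|^2|f_a|(e^\sigma r)^{-a}+\sum_{a,b}|a||b||B_{ab}|(e^\sigma r)^{-a}(e^{\sigma+2\varepsilon}r)^{-b}.$$
For states in $E_K$, coordinatewise convergence implies convergence in $\mathcal B_0$, by Proposition 2.3. The formulas for $L,S_a,v_a,\lambda$ make sense for any such $W$, with $f,B$ in place of $F_a,F_{ab}$.

Let $T_K$ be the span of $1$ and the $v_a$ with $|a|\le K$. We always take $K$ so large that $T_K\to N$ is onto at $W^*$. Consider the map of free parts induced by
$$\mathcal S\oplus T_K\ni(S,v)\longmapsto S\,\partial L+v,\tag{6}$$
with the constant term of the image read from the first component. At $W^*$ it is onto and has finite-dimensional kernel. For $\sigma\in\{4\varepsilon,5\varepsilon\}$ it depends holomorphically on $W\in\mathcal B_\varepsilon$. It therefore has a right inverse that is holomorphic near $W^*$ and real for real $W$.

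### 3.2. The cubic form

At a subcritical weight, put $F'''(v,v',v'')=\sum F_{abc}v^av'^bv''^c$ and
$$Y(v,v',v'')=F'''(v,v',v'')+\Big\langle\frac{vv'v''}{\partial L}\Big\rangle .$$

**Proposition 3.2.** *Let $x\in E_K$ be subcritical, with $W(x)$ close to $W^*$. Then $Y$ descends to $N$, and $Y(\lambda v,v',v'')=Y(v,\lambda v',v'')$. The norms of $Y$ and $F'''$ on $T$ are at most $CH$, uniformly in $x$.*

*Proof.* By Cauchy's estimates, $Y(\cdot,\cdot,v_c)$ is bounded for each $c$. The derivation $\nabla_c=\partial_c-(v_c/\partial L)\partial$ kills $L$. Integration by parts gives $\partial_c\langle e_1g\,\partial L\rangle=\langle e_1(\nabla_cg)\partial L\rangle$, so $\nabla_c$ commutes with $\mu$.

For a holomorphic family $S(x)\in\mathcal S$ we have $\partial_cS\equiv-\sum_bF'''(\partial S,v_c,v_b)w^{-b}$ modulo $\mathcal S$. Hence $\langle(\nabla_cS)v\rangle=-Y(\partial S,v,v_c)$ for $v\in T$. Applying this to $\mu S$ and using (5), we obtain
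$$Y(\lambda\partial S+S\,\partial L,\,v,\,v_c)=Y(\partial S,\lambda v,v_c).\tag{7}$$

Take $S=S_a$ and $v=v_b$. The left side of (7) is symmetric in $b$ and $c$. So $\lambda$ can be moved between any two of $v_a,v_b,v_c$, and then (7) gives $Y(S_a\partial L,v_b,v_c)=0$. For constant $S$, the same vanishing is immediate from (7).

It remains to allow an argument equal to $1$. We have $Y(S\,\partial L,v,1)=\langle Sv\rangle=0$, and $Y(\lambda v,v',1)=\langle Lvv'/\partial L\rangle-v^0v'^0$ is symmetric in $v,v'$. Together with (7) for $v=1$, this proves the algebraic claims.

By the right inverse of (6), the norm of $Y$ is controlled by its values on $T_K$. These are $O(H)$ by Lemma 2.2. ∎

### 3.3. Regular flows

We use the abstract Cauchy–Kovalevskaya theorem [Ni, Ns] in the following form. Suppose that, for all $\sigma<\sigma'$, a map $\mathcal G$ sends a ball of fixed radius around $W^*$ in $\mathcal B_\sigma$ holomorphically to $\mathcal B_{\sigma'}$, with norm at most $C/(\sigma'-\sigma)$. Then there is a $\delta>0$ such that, for every $W(0)$ close to $W^*$ in $\mathcal B_0$, the equation $\dot W=\mathcal G(W)$ has a unique holomorphic solution in $\mathcal B_{\varepsilon/2}$ for $|s|<\delta$. The solution is holomorphic in $W(0)$, and $W(s)-W(0)=O(s)$ uniformly. We call such an equation *regular*.

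**Proposition 3.3.** *Let $P$ be a real polynomial. Suppose that at $W^*$*
$$v=P(\lambda)1-S\,\partial L,\tag{8}$$
*with real $v\in T_K$ and real $S\in\mathcal S\subset\mathcal A_{5\varepsilon}$. Then $v$ and $S$ extend holomorphically to nearby $W$, so that* (8) *holds at every nearby state. Along the trajectories of the vector field $X=\sum_{|a|\le K}v^a(W(x))\,\partial_a$, the function $W(x)$ satisfies a regular equation.*

*Proof.* The extension is given by the right inverse of (6). By Proposition 3.2, $Y(v,v_a,v_b)=Y(1,P(\lambda)v_a,v_b)$. Moreover,
$$\lambda^mv_a=L^mv_a-\sum_{j+j'=m-1}\langle e_1L^jv_a\rangle\,e_1L^{j'}\partial L.$$
Let $P_m$ be the coefficients of $P$, and put $\theta=(P(L)-v)/\partial L$. We get
$$\dot x_a=v^a,\qquad\dot f_a=\sum_bB_{ab}v^b,\qquad\dot B_{ab}=\langle\theta v_av_b\rangle-\sum_{j,j'\geq 0}P_{j+j'+1}\langle e_1L^jv_a\rangle\langle e_1L^{j'}v_b\rangle.\tag{9}$$
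If $B$ is not symmetric, we form $v_a$ from the entries $B_{ac}$, and we form $v_b$ and $v$ from the entries $B_{cb}$.

For $W$ near $W^*$ in $\mathcal B_\sigma$, the function $\theta$ is bounded in $\mathcal A_t$ for $\sigma\le t\le5\varepsilon$. Expand $|a||b|\langle\theta v_av_b\rangle$ into four terms.

- The term without $B$ involves the coefficient of $w^{-|a|-|b|}$ in $\theta$. Since the two radii in the norm differ, it is controlled by $\partial\theta$.
- The two terms linear in $B$ are convolutions of $\theta$ with $|a||b|B_{ab}$ in one index, multiplied by the degree of that index.
- The quadratic term involves only the coefficients of $\theta$ at positive powers, and it is bounded in $\mathcal B_\sigma$.

The finite sum in (9) is also bounded in $\mathcal B_\sigma$, and $\dot f_a$ loses one factor $|a|$. Thus every term loses at most one derivative, which costs $C/(\sigma'-\sigma)$. ∎

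By analytic continuation, a solution of (9) starting at $W(x(0))$ equals $W(x(s))$ for as long as $x(s)$ remains subcritical. The same holds for nearby complex trajectories.

Put $\eta^{de}=(k+l)x_{i,k+l}$ for $d=(i,k)$ and $e=(i,l)$, and $\eta^{de}=0$ if the colours differ. The flows with $P=0$ will be called *rulings*. Along them, the third derivatives satisfy a Riccati equation.

**Proposition 3.4.** *For a ruling and fixed $a,b,c$ we have, uniformly near $W^*$,*
$$XF_{abc}=-\sum_{d,e}\eta^{de}F_{abd}\,F'''(\partial S,v_c,v_e)+O(H).\tag{10}$$

*Proof.* Freeze the free part of $S$ at the given point, and apply $\partial_c$ to the identity $F'''(S\,\partial L,v_a,v_b)=-\langle Sv_av_b\rangle$. The derivative of $F'''$ contributes $-XF_{abc}$. The derivative of $S$ is $-\sum_eF'''(\partial S,v_c,v_e)w^{-e}$, and on the left side it contributes the quadratic term of (10). All remaining terms are $O(H)$ by Proposition 3.2. ∎

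## 4. A criterion for subcriticality

### 4.1. Positive functionals

Write $L_{i,k}\ge0$ for the coefficients of $L$. For $\varphi\in N^*$ and $a=(i,m)$, the definitions give
$$\varphi(\lambda v_a)=\sum_kL_{i,k-m}\varphi_{i,k}+\sum_{j,k,l}l\,x_{j,k+l}F_{a,(j,l)}\varphi_{j,k}+G_a\varphi(1).\tag{11}$$
We write the first two sums as $\sum_bM(a,b)\varphi_b$, so that $M\ge0$. If $\varphi(1)=0$, then the equation $\varphi(S_a\partial L)=0$ reads
$$\sum_k\frac{k-m}mL_{i,k-m}\varphi_{i,k}=\sum_{j,k,l}(k+l)x_{j,k+l}F_{a,(j,l)}\varphi_{j,k}.\tag{12}$$

**Lemma 4.1.** *Suppose that $W^*=\lim W(x_j)$ with $H(x_j)$ bounded. If $\varphi\in N^*$ satisfies $\varphi(\lambda^m1)=0$ for all $m\ge0$ and $\varphi_a\ge0$ for all $a$, then $\varphi=0$.*

*Proof.* These functionals form a closed pointed cone, which by (11) is preserved by $\varphi\mapsto\varphi\circ\lambda$. Suppose that the cone is non-zero. By the Perron–Frobenius theorem for cones, it contains an eigenvector $\varphi$, with eigenvalue $\Lambda\ge0$. In fact $\Lambda>0$, because $\Lambda\varphi_{i,k+1}\ge F_{(i,1)}\varphi_{i,k}$. Then
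$$Q(a,b)=\frac{M(a,b)\varphi_b}{\Lambda\varphi_a}$$
is a Markov kernel on the support of $\varphi$.

We first show that this chain does not tend to infinity. By (12) and the inequality $\log(k/m)\le(k-m)/m$,
$$\Lambda\varphi_a\sum_bQ(a,b)\log\frac{|b|}{|a|}\le\sum_{j,l}F_{a,(j,l)}\sum_kx_{j,k+l}\varphi_{j,k}\big(k+l+l\log k-l\log|a|\big).$$
Under the weights $x_{j,k+l}\varphi_{j,k}$, when they are not all zero, the mean of $k$ is bounded uniformly in $j$ and $l$. This is clear for a finite colour. For a regular colour it follows from (3) and $\varphi_{j,k}=O(r_j^k)$, where $r_j<1$. So the right side is non-positive for large $|a|$. Thus $\log|a|$ is a non-negative supermartingale outside a finite set, and almost surely the chain visits some index infinitely often.

By Proposition 3.2, after passing to a subsequence, the forms $Y$ converge on basis vectors to a bounded form at $W^*$. This form has the same algebraic properties, and its coefficients $F_{abc}$ are non-negative.

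Put $\Phi=\sum_a\varphi_aw^{-a}$, so that $\varphi(v)=\langle\Phi v\rangle$ on $T$. Then $\Phi\,\partial L\in\mathcal S^\perp=T$, and the coefficients of this element at positive powers of $w$ are non-negative. Also $(\mu-\Lambda)\Phi\in T^\perp=\mathcal S$. By (5), the class of $\Phi\,\partial L$ in $N$ is annihilated by $\lambda-\Lambda$.

Choose $b$ with $\varphi_b>0$ and define
$$\chi(v)=Y(\Phi\,\partial L,v_b,v)=F'''(\Phi\,\partial L,v_b,v)+\langle\Phi v_bv\rangle.$$
Then $\chi_a\ge0$, $\chi\circ\lambda=\Lambda\chi$ and $\chi(1)=\varphi_b>0$. By (11), the non-negative function $\chi_a/\varphi_a$ is strictly superharmonic for $Q$ at every index. This forces the expected number of visits to each index to be finite, a contradiction. ∎

### 4.2. Blow-up of the third derivatives

**Proposition 4.2.** *Let $x_j$ be subcritical weights in a fixed slice that converge to an admissible weight $x^*$. If $H(x_j)$ is bounded, then $x^*$ is subcritical.*

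*Proof.* We may assume that $W(x_j)\to W^*$. Let $V\subset N^*$ be the space of real functionals that kill all $\lambda^m1$. By Lemma 4.1 and compactness, for $K$ large no non-zero $\varphi\in V$ has $\varphi_a\ge0$ for all $|a|\le K$. By linear programming duality, $V$ kills a vector $v=\sum_{|a|\le K}v^av_a$ with all $v^a>0$. This vector has the form (8).

Start the corresponding regular flow at $W(x_j)$, with $j$ large. We obtain a curve
$$x_a(s)=x_a(0)+\sum_{m\ge1}\xi_{a,m}s^m,\qquad\xi_{a,1}\ge c,\qquad|\xi_{a,m}|\le C^m\qquad(|a|\le K),$$
with real coefficients and constants independent of $j$. The function $\Psi=\sum_{|a|\le K}F_a$ extends holomorphically along this curve to $|s|<\delta$.

Put $\vartheta(t)=\sum_{m\ge1}t^m/m^2$. The coefficients of $\vartheta^2$ are bounded by a constant times those of $\vartheta$. Hence, for a small fixed $\epsilon$, the $m$-th coefficient of $x_a(\epsilon\vartheta(t))$ is at least $c\epsilon/(2m^2)$ for all $m\ge1$.

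Now $\Psi(x(\epsilon\vartheta(t)))$ is holomorphic in the unit disc, and it is a composition of series with non-negative coefficients. So the series $\Psi$ converges at $x(\epsilon\vartheta(1/2))$. This point exceeds $x_j$ by at least $c\epsilon/4$ in every coordinate of the slice. For large $j$ it therefore exceeds $x^*$ strictly. A dessin of non-zero weight has at least $n/K$ black faces, so $x^*$ is subcritical. ∎

## 5. The critical point

From now on $W^*=\lim_{\tau\uparrow\tau_c}W(x(\tau))$.

### 5.1. Two rulings

**Lemma 5.1.** *For $K$ large, the following hold at $W^*$, with $\sigma=5\varepsilon$.*

a) *There is an $S\in\mathcal S$ such that $\partial S=v_o$ in $N$, the vector $v=-S\,\partial L$ lies in $T_K$, and $v^a>0$ for all inactive $a$ with $|a|\le K$.*

b) *Let $\varphi\in N^*$ satisfy $\varphi(1)=0$ and $\varphi_a>0$ for all $a$. There is an $S'\in\mathcal S$ such that $\varphi(\partial S')\ne0$, the vector $v'=-S'\partial L$ lies in $T_K$, and $v'^a=0$ for all inactive $a$.*

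*Proof.* We work over $\mathbb R$. Since $N$ does not depend on $\sigma$, the map $\partial:\mathcal S\to N$ is bounded. Let $\mathcal S_1$ be its kernel.

a) In the finite-dimensional space $T/(\mathcal S_1\partial L+\mathbb R1)$, consider the convex cone generated by $\pm v_a$ for active $a$ and by $v_a$ for inactive $a$. Let $\xi$ be a functional that is non-negative on this cone. Then $\xi_a=0$ for active $a$, and $\xi_a\ge0$ for all $a$.

Let $i$ be a finite colour. The element $(e_i-e_3)L^m=\mu^m(e_i-e_3)$ lies in $\mathcal S_1$, since its derivative is $m(e_i-e_3)L^{m-1}\partial L$. Therefore
$$\sum_kk\,\xi_{i,k}\,[w^k]L_i^{m+1}=0\qquad\text{for all }m.$$
Since $L_{i,-1}$ and $L_{i,d_i}$ are positive, each $k$ occurs in some power of $L_i$. Hence $\xi=0$, and the cone is the whole space.

Finitely many of the generators then suffice, and we take $K$ large enough to include them. Write the class of $-S_o\partial L-\sum v_a$ as an element of the cone, the sum being over the inactive $a$ with $|a|\le K$. This gives the required $S\in S_o+\mathcal S_1$.

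b) Let $T'$ be the closed span of $1$ and the active $v_a$, and put $\mathcal S'=\{S\in\mathcal S:S\,\partial L\in T'\}$. The subspace $\mathcal S'\partial L$ is closed and of finite codimension in $T'$, so its finitely supported vectors are dense in it. Thus the whole image of $\partial:\mathcal S'\to N$ is attained with one value of $K$. It remains to show that $\varphi\circ\partial$ does not vanish on $\mathcal S'$.

Let $I_0$ be the finite set of types $(j,l)$ with $j$ a finite colour and $l<d_j$. A finite sum $\sum_ms^mS_{(3,m)}$ belongs to $\mathcal S'$ as soon as $\sum_ms^mF_{(3,m),b}=0$ for all $b\in I_0$. Suppose that $\varphi\circ\partial$ vanishes on $\mathcal S'$. Then the sequence $\varphi_{3,m}$ is a linear combination of the sequences $F_{(3,m),b}$ with $b\in I_0$. So (12) gives
$$\sum_{l\ge1}l\,q_l\,\varphi_{3,m+l}\ \ge\ c\,m\sum_{b\in I_0}F_{(3,m),b}\ \ge\ c'm\,\varphi_{3,m}.$$
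Multiply by $r^{-m}$, where $r_3<r<1$, and sum over $m\ge m_0$. After cancelling the finite positive sum $\sum_{m\ge m_0}\varphi_{3,m}r^{-m}$, we get $\sum_ll\,q_lr^l\ge c'm_0$ for every $m_0$. This is absurd. ∎

### 5.2. The leading singularity has rank one

Let $X$ be the ruling given by Lemma 5.1 a), and let $W(s)=(\gamma(s),f(s),B(s))$ be the solution of (9) with $W(0)=W^*$.

**Lemma 5.2.** *For small $s>0$, the weight $\gamma(s)$ is subcritical, $W(s)=W(\gamma(s))$, and $H(\gamma(s))\le C/s$.*

*Proof.* Start the flow at $W(x(\tau))$, with $\tau<\tau_c$ close to $\tau_c$. For a fixed short time the solution stays close to $W^*$. The weights stay admissible, since the inactive coordinates increase.

By Proposition 3.2 and continuity, $F'''(\partial S-v_o,\cdot,\cdot)$ has norm at most $\epsilon H+C$, where $\epsilon\to0$ as $W\to W^*$. So, while the weights are subcritical, (10) and Lemma 2.2 give
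$$\frac d{ds}F_{ooo}\le-cF_{ooo}^2+CF_{ooo}.$$
In particular, $H$ stays bounded. By Proposition 4.2 and Lemma 2.2 b), the trajectory cannot leave the subcritical set. The same inequality gives $H\le C/s$, uniformly in $\tau$. Let $\tau\uparrow\tau_c$ and apply Proposition 4.2 once more. ∎

Fix a small $s_0>0$. For $x'\in E_K$ near $\gamma(s_0)$, let $W(s,x')$ be the solution of (9) with $W(s_0,x')=W(x')$. It is holomorphic for $s$ in a neighbourhood of $[0,s_0]$, and $W(0,\gamma(s_0))=W^*$. Let $J(s)$ be the Jacobian matrix of its first component with respect to $x'$, at $x'=\gamma(s_0)$. For $0<s\le s_0$, this is the derivative of the flow of the holomorphic vector field $X$, so it is invertible.

**Proposition 5.3.** *There is a $\varphi\in N^*$, with $\varphi(1)=0$ and all $\varphi_a>0$, such that*
$$\lim_{s\downarrow0}sF_{abc}(\gamma(s))=\varphi_a\varphi_b\varphi_c.$$

*Proof.* For $s>0$ we have $\partial B_{ab}/\partial x'=(F_{abc})_{|c|\le K}\,J(s)$. Hence $F_{abc}(\gamma(s))$ is meromorphic at $s=0$ for $|c|\le K$. By Proposition 3.2 and the right inverse of (6), it is meromorphic for all indices.

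By Lemma 5.2, the pole is at most simple. Let $\bar F_{abc}$ be the residue. Since $x^c$ is not subcritical, Proposition 4.2 shows that $H(\gamma(s))\to\infty$. By Lemma 2.2, all $\bar F_{abc}$ are therefore positive. The form $\bar F=\lim sY$ descends to $N$ and kills $1$.

The coefficient of $s^{-2}$ in (10) is
$$\bar F_{abc}=\sum_{d\in I}A(c,d)\bar F_{abd},\qquad A(c,d)=\sum_e\eta^{de}\bar F_{oce},\tag{13}$$
where $I$ is the set of $d$ with $\eta^{de}>0$ for some $e$. On $I$ the kernel $A$ is strictly positive. Taking $a=o$ in (13) and contracting the index $b$ with $\eta$ gives $A^2=A$.

It follows that $A(c,d)\bar F_{ood}/\bar F_{ooc}$ is a strictly positive idempotent Markov kernel on $I$. Such a kernel is irreducible and recurrent, so its non-negative harmonic functions are constant. By (13), the ratio $\bar F_{abc}/\bar F_{ooc}$ is thus independent of $c$, first on $I$ and then everywhere. By symmetry, $\bar F$ is the cube of a positive functional. ∎

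### 5.3. The fold

We regard the entries of $W(0,x')$ as functions of $x'$. Put $u=B_{oo}$, and let $u_c$ be its value at $W^*$. Write $x=(x_o,x^\perp)$.

**Lemma 5.4.** *The functions $(u,x^\perp)$ are local coordinates near $x'=\gamma(s_0)$.*

*Proof.* Consider a variation $\dot x'$ with $\dot u=0$ and $\dot x^\perp=0$ at $s=0$. The variation of $B_{ab}(s)$ is $\sum_cF_{abc}(J(s)\dot x')_c$, and it is bounded as $s\to0$. By Proposition 5.3, $\varphi(J(0)\dot x')=0$. Since $\varphi_o>0$, this gives $J(0)\dot x'=0$.

The variation of $B_{ab}$ at $s=0$ is then $\varphi_a\varphi_b\,\varphi(J'(0)\dot x')$, which vanishes because $\dot u=0$. The variation of $f$ is $BJ(0)\dot x'=0$. So the solution of the linearization of (9) vanishes at $s=0$. The equation forces all its Taylor coefficients to vanish, and hence $\dot x'=0$. ∎

We may therefore write $x_o=\Theta(u,x^\perp)$, with $\Theta$ real-analytic. Put $h=\partial_u\Theta$. By the proof of Lemma 5.2, this chart contains the states $W(x(\tau))$ for $\tau<\tau_c$ close to $\tau_c$, and $W(\gamma(s))$ for small $s>0$. Near each of these points, $u=F_{oo}$ and $h=1/F_{ooo}$. In particular, $h$ vanishes at $W^*$.

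Let $x^\perp(y)$ be a curve of the form $x_a^ce^{y\omega_a}$, and write $\Theta(u,y)$ for $\Theta(u,x^\perp(y))$. Let $\tau_c(y)$ be the corresponding radius of convergence. By Hölder's inequality, $\log\tau_c(y)$ is concave.

Fix $u_1<u_c$ close to $u_c$. For small real $y$, the inverse function of $\Theta(\cdot,y)$ near $u_1$ is $F_{oo}$, a series in $\tau$ with non-negative coefficients. By Pringsheim's theorem,
$$h(\cdot,y)>0\text{ on }[u_1,u)\quad\Longrightarrow\quad\tau_c(y)\ge\Theta(u,y),\ \text{ with equality if }h(u,y)=0.\tag{14}$$

**Proposition 5.5.** *At $W^*$ we have $\partial_u^2\Theta<0$.*

*Proof.* Let $X'$ be the ruling given by Lemma 5.1 b), applied to the functional $\varphi$ of Proposition 5.3. By (9), its components in the coordinates $(u,x^\perp)$ are holomorphic. Evaluating (10) at $\gamma(s)$ and letting $s\to0$, we find that at $W^*$
$$X'h=\varphi(\partial S')\,\varphi_o^{-3}\sum_{d,e}\eta^{de}\varphi_d\varphi_e\ne0.$$

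Suppose that $\partial_uh=0$ at $W^*$. At this point $X'$ has no inactive components. So there is a curve $x^\perp(y)$ as above with $\partial_yh>0$ at $(u_c,0)$. Near this point,
$$h(u,y)=h(u,0)+y\,\kappa(u,y),\qquad\kappa>0.$$
Here $h(u,0)$ is positive for $u<u_c$ and vanishes at $u_c$ to some order $m\ge2$.

For small $y>0$, the function $h$ is positive on $[u_1,u_c]$ and is at least $cy$ on $[u_c,u_c+cy^{1/m}]$. For small $y<0$, it is positive up to $u_c-C|y|^{1/m}$ and is $O(|y|)$ from there to $u_c$. By (14),
$$\tau_c(y)\ge\Theta(u_c,y)+c'y^{1+1/m}\quad(y>0),\qquad\tau_c(y)\ge\Theta(u_c,y)-C'|y|^{1+1/m}\quad(y<0).$$

These two bounds and concavity show that $\log\tau_c$ is differentiable at $0$, with the same value and derivative as $\log\Theta(u_c,y)$. Concavity then gives $\tau_c(y)\le\Theta(u_c,y)+O(y^2)$. This contradicts the first bound, since $1+1/m<2$. Hence $\partial_uh\ne0$. The sign is negative because $h(u,0)>0$ for $u<u_c$. ∎

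## 6. Proof of the main result

### 6.1. The rest of the circle of convergence

The following argument is a weighted form of the pattern theorem of Bender, Gao and Richmond [BGR].

**Lemma 6.1.** *The series $Z(\tau)=\sum Z_n\tau^n$ continues analytically to every point $\tau_c\zeta$ with $|\zeta|=1$ and $\zeta^\varpi\ne1$.*

*Proof.* A *monogon* of a rooted map is a disc that is bounded by a loop and does not contain the root corner. Two monogons are either nested or have disjoint interiors. We define two monogons $\mathsf A$ and $\mathsf B$.

In case (M), they contain only a path attached by one end to the base vertex, with one edge for $\mathsf A$ and two for $\mathsf B$.

In case (T), both begin with a collar of two triangles. The triangles share two parallel edges, and their third sides are the outer loop and an inner loop. The inner loop is filled with the one-triangle monogon for $\mathsf A$, and with the three-triangle monogon without interior loops for $\mathsf B$.

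In each case, $\mathsf A$ and $\mathsf B$ contribute equally to the degree of the base vertex, and $\mathsf B$ has $\varpi$ more edges. Neither contains $\mathsf A$ or $\mathsf B$ properly. Their occurrences in a map are therefore disjoint and can be switched independently. A switch from $\mathsf A$ to $\mathsf B$ multiplies the weight by $\kappa\tau^\varpi$, for a constant $\kappa>0$.

Let $Z(\tau,t)$ be the series with an additional weight $t$ per occurrence. We claim that there is a $c>0$ such that
$$Z\big(\tau_c(1+c\epsilon),1-\epsilon\big)\le Z(\tau_c,1)<\infty\qquad(0<\epsilon\le\tfrac12).\tag{15}$$
Finiteness follows from Proposition 2.3. Write $Z(\tau_c,1)$ as a sum over maps in which some occurrences are marked, with weight $\epsilon$ for a marked occurrence and $1-\epsilon$ for an unmarked one. Fix a filled digon that is larger than $\mathsf B$ and contains one marked occurrence. Inserting it at an arbitrary set of edges of a map is an injective operation. Each insertion changes the weight by a bounded factor, and it creates a bounded number of unmarked occurrences. Summing over the sets of edges proves (15).

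Near $\tau_c\zeta$ we have $|1+\kappa\tau^\varpi|\le(1-\epsilon)(1+\kappa|\tau|^\varpi)$ for some $\epsilon>0$. Group together the maps that differ by switches. The grouped series is dominated by $Z(|\tau|,1-\epsilon)$, so by (15) it converges uniformly near $\tau_c\zeta$. ∎

### 6.2. Proof of Theorem 1.2

a) By Proposition 5.5, we can solve $\tau=\Theta(u,0)$ for $u$. This gives a convergent Puiseux expansion
$$F_{oo}(x(\tau))=u_c-c\,(1-\tau/\tau_c)^{1/2}+O(1-\tau/\tau_c),\qquad c>0.$$
By (1), the left side equals $\frac12\sum_n(n-1)Z_n\tau^{n-2}$. The series $Z$ depends only on $\tau^\varpi$. By Lemma 6.1, as a function of $\tau^\varpi$ it has a single singularity on its circle of convergence. The transfer theorem [FS, Chapter VI] gives $(n-1)Z_n\sim C\tau_c^{-n}n^{-3/2}$ along the multiples of $\varpi$, with $C>0$.

b) Adjoin $y$ to the state, with the equation $\dot y=0$. The positive part of $L$ is holomorphic in $y$ in each $\mathcal A_\sigma$, because the radii of the regular colours are less than $1$. The deformation multiplies the weight of a dessin by a factor of modulus at most $e^{C|y|n}$. Hence $W(x,y)$ is holomorphic, with values in $\mathcal B_0$, near $(x,0)$ for every subcritical $x$.

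The algebraic identities of Section 3 follow from identities of power series, so they remain valid, and equation (9) is still regular. The chart of Lemma 5.4 therefore extends to small $y$. We obtain a real-analytic function $\Theta(u,y)$ for which (14) holds. By Proposition 5.5 and the implicit function theorem, $h(\cdot,y)$ has a simple first zero $u_c(y)$ that depends analytically on $y$. By (14), $\tau_c(y)=\Theta(u_c(y),y)$, which is real-analytic. ∎

Corollary 1.3 follows. Indeed, its weights are regular for $\alpha\ge-1$, and both $\log k$ and $(k-6)^2/k$ are $O(k)$.
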